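\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\at}{\mathrm{at}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Solutions of the Selberg trace formula with large oscillation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study pairs of sequences, playing the roles of eigenvalues and lengths, which satisfy the Selberg trace formula of a closed hyperbolic surface exactly and with integer multiplicities. In every genus we construct such a pair which satisfies the Riemann hypothesis, while the error term is $\Omega(x^{3/4})$ in the prime geodesic theorem and $\Omega(T/\log T)$ in Weyl's law. Thus neither of the two classical estimates can be improved on the basis of the trace formula alone, and the trace formula admits no converse theorem. We also determine the optimal constant in the bound for eigenvalue multiplicities. In large genus $g$ the examples can be given systole $2\log g+O(1)$ and kissing number $\gg g^{2}/\log g$.
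\end{abstract}

\maketitle

\section{Introduction}

The size of the error term in the \emph{prime geodesic theorem} is a long-standing problem in the spectral theory of hyperbolic surfaces. Apart from finitely many exceptions, the non-trivial zeros of the Selberg zeta function lie on the critical line, and one expects an error $O_{\varepsilon}(x^{1/2+\varepsilon})$. Nevertheless, for a general closed surface the best known bound has been $O(x^{3/4})$ since the 1970s. Its proof uses only the Selberg trace formula. In this paper we settle the question of whether the trace formula implies anything better.

Let $\FF$ be the space of real, even, smooth functions of compact support on $\R$, and put $\hat f(r)=\int_{\R}f(t)e^{irt}\dd t$. A \emph{Selberg system} of genus $g\ge2$ consists of two unbounded sequences of real numbers, the \emph{eigenvalues} $0=\lambda_{0}<\lambda_{1}\le\lambda_{2}\le\dots$ and the \emph{lengths} $0<\ell_{1}\le\ell_{2}\le\dots$, such that, with $\lambda_{j}=1/4+r_{j}^{2}$,
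\begin{equation}\label{eq:trace}
\sum_{j\ge0}\hat f(r_{j})=2(g-1)\int_{0}^{\infty}\hat f(r)\,r\tanh(\pi r)\dd r+\sum_{j\ge1}\sum_{k\ge1}\frac{\ell_{j}f(k\ell_{j})}{\sinh(k\ell_{j}/2)}
\end{equation}
for every $f\in\FF$, the left-hand side converging absolutely. By Selberg's theorem \cite{Selberg} (see also \cite[Ch.\ 9]{Buser}), the Laplace eigenvalues and the lengths of the unoriented primitive closed geodesics of a closed oriented hyperbolic surface form such a system. We attach to each system the counting functions
\[
\psi(x)=2\sum_{\substack{j,k\ge1\\ k\ell_{j}\le\log x}}\ell_{j},\qquad N(T)=\sum_{\lambda_{j}\le1/4+T^{2}}1,\qquad m(T)=\sum_{\lambda_{j}=1/4+T^{2}}1 .
\]
The inequality $\lambda_{1}\ge1/4$ is the \emph{Riemann hypothesis} for the system.

For a surface with $\lambda_{1}\ge1/4$, the work of Huber \cite{Huber}, Hejhal \cite{Hejhal} and Randol \cite{Randol77} gives
\begin{equation}\label{eq:pgt}
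\psi(x)=x+O(x^{3/4}).
\end{equation}
Smaller eigenvalues only add secondary main terms. On the spectral side one has \cite{Berard,Hejhal,Randol78}
\begin{equation}\label{eq:weyl}
N(T)=(g-1)T^{2}+O(T/\log T),\qquad\text{and hence}\qquad m(T)\ll T/\log T.
\end{equation}
Iwaniec \cite{Iwaniec} lowered the exponent $3/4$ for the modular group by means of the Kuznetsov formula, and further improvements are known for that group and for other congruence groups \cite{AcostaReche,Koyama,LuoSarnak,SoundYoung}. In general \eqref{eq:pgt} still stands; see \cite{Avdispahic} for a recent account. The difficulty of going beyond \eqref{eq:weyl}, even for the modular group, is discussed by Sarnak \cite{Sarnak}.

The proofs of \eqref{eq:pgt} and \eqref{eq:weyl} exploit that the eigenvalues and the lengths enter \eqref{eq:trace} with non-negative weights. They do not exploit that both sets are discrete and that all weights are integers, although this is what makes the Selberg zeta function an entire function with an Euler product. It is conceivable that these conditions force better estimates, or even that every Selberg system comes from a Fuchsian group, in the spirit of Hamburger's characterization of $\zeta(s)$. Adve \cite{Adve} recently proved such a converse theorem for the hyperbolic bootstrap equations, which involve triple products of eigenfunctions as well as eigenvalues. Our first theorem rules out both possibilities for the trace formula.

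\begin{theorem}\label{th:main}
For every $g\ge2$ there exists a Selberg system of genus $g$ with $\lambda_{1}>1/4$ and the following properties.
\begin{enumerate}
\item $\psi(x)=x+\Omega(x^{3/4})$.
\item $\displaystyle\limsup_{T\to\infty}\frac{m(T)\log T}{T}=2\pi(g-1)$. In particular, $N(T)=(g-1)T^{2}+\Omega(T/\log T)$.
\item The numbers $e^{\ell_{j}}$ generate a field of infinite transcendence degree over $\Q$.
\end{enumerate}
\end{theorem}

Assertions (1) and (2) are best possible, the latter including its constant (Proposition \ref{prop:upper}). Assertion (3) shows that the lengths do not belong to any finitely generated Fuchsian group. Indeed, for such a group the numbers $2\cosh(\ell_{j}/2)$ are traces, up to sign, and so lie in a finitely generated field. We shall also see that every exponent between $1/2$ and $3/4$ occurs in the prime geodesic theorem (Corollary \ref{cor:alpha}). We stress that these are statements about Selberg systems. They leave the conjectured exponent $1/2+\varepsilon$ for surfaces open, but show that any progress on it needs information that is not contained in \eqref{eq:trace}.

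The trace formula is also used as the genus grows. By linear programming, Fortier Bourque and Petri \cite{FBP} deduced from it that a surface of large genus has systole $\ell_{1}<2\log g+2.409$, and that its kissing number, which is twice the multiplicity of $\ell_{1}$, is $O(g^{2}/\log g)$. The latter order of magnitude is due to Parlier \cite{Parlier}. Selberg systems attain both bounds up to the constants.

\begin{theorem}\label{th:systole}
If $g$ is sufficiently large, the system in Theorem \ref{th:main} can be chosen such that $\ell_{1}>2\log g-7$ and $\ell_{1}$ has multiplicity at least $g^{2}/(400\log g)$.
\end{theorem}

Theorem \ref{th:main} is a counterpart of the theorem of Diamond, Montgomery and Vorhauer \cite{DMV} that the error term of de la Vall\'ee Poussin is optimal for Beurling primes. As in that paper and in \cite{BDR,BV,Zhang}, we first build an example in which measures replace the sequences, and then make it discrete. For Beurling systems only the primes have to be discretized, and an error is tolerated. Here both sides of an exact identity must become discrete, and rounding one side disturbs the other. We use the fact that the rounding error of each side has a Fourier transform which is small compared to the density of the opposite side. Each side can therefore absorb the error of the other, and a fixed point theorem makes the two corrections consistent.

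Fixed point arguments that prescribe a Fourier transform on an interval by moving points go back to Kargaev \cite{Kargaev}; see also \cite{KL}. For the modular invariance equation of two-dimensional conformal field theory, solutions with positive integer multiplicities were recently obtained by Chang, Liu and Ma \cite{CLM} through a recursive construction.

Section \ref{sec:prelim} contains the upper bounds and a continuous solution of the trace formula. The discretization theorem is proved in Section \ref{sec:discrete}. In Section \ref{sec:clusters} we insert lengths and eigenvalues of high multiplicity. The proofs of Theorems \ref{th:main} and \ref{th:systole} are completed in Sections \ref{sec:anygenus} and \ref{sec:largegenus}.

We write $F=\Omega(G)$ if $\limsup|F|/G>0$. The unit mass at $a$ is denoted by $\delta_{a}$. The space $C^{2}(\R)$ carries the topology of locally uniform convergence of functions and their first two derivatives. Implied constants may depend on the genus and on other fixed data, unless they are said to be absolute.

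\section{The trace formula}\label{sec:prelim}

We begin by checking that the classical arguments apply to all Selberg systems.

\begin{proposition}\label{prop:upper}
Every Selberg system of genus $g$ satisfies $m(T)\le(2\pi(g-1)+o(1))T/\log T$. If $\lambda_{1}\ge1/4$, it also satisfies \eqref{eq:pgt}.
\end{proposition}

\begin{proof}
Given $\varepsilon>0$, choose a non-negative $\gamma\in\FF$ supported in $[-1/2,1/2]$ with $\gamma(0)>0$, $\int\gamma=1$ and $\int\gamma^{2}\le1+\varepsilon$. Since $|\Im r_{j}|\le1/2$, the test functions $\gamma(t-s)+\gamma(t+s)$ show that
\[
\sum_{k\ell_{j}\le S}\frac{\ell_{j}}{\sinh(k\ell_{j}/2)}\ll e^{S/2}.
\]
For $S,T\ge1$ we next take $f(t)=2S^{-1}(\gamma*\gamma)(t/S)\cos(Tt)$, for which $\hat f(r)=\hat\gamma(S(r-T))^{2}+\hat\gamma(S(r+T))^{2}$. The lengths and the finitely many non-real $r_{j}$ contribute $O(e^{S/2})$, so
\[
\sum_{r_{j}\ge0}\hat\gamma(S(r_{j}-T))^{2}\le4\pi(g-1)(1+\varepsilon)\frac{T}{S}+O(e^{S/2}).
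\]
The choice $S=2\log T-4\log\log T$ gives the first assertion. The choice $S=1$ shows that $[T,T+1]$ contains $O(T)$ of the $r_{j}$.

Now let $\lambda_{1}\ge1/4$, $y\ge2$ and $0<\delta<\min(1,\ell_{1})$. Let $f$ be the convolution of $2\sinh(|t|/2)1_{[-y,y]}(t)$ with $\delta^{-1}\gamma(t/\delta)$, and put $\Gamma=\hat\gamma(i\delta/2)\ge1$. The double sum in \eqref{eq:trace} lies between $\Gamma\psi(e^{y-\delta})$ and $\Gamma\psi(e^{y+\delta})$, while $\hat f(i/2)=2\Gamma(\cosh y-1)$. For $r\ge0$ we have $\hat f(r)\ll e^{y/2}(1+r)^{-1}(1+\delta r)^{-2}$, so the remaining terms are $O(e^{y/2}/\delta)$. Taking $\delta=x^{-1/4}$ and $y=\log x\pm\delta$ yields \eqref{eq:pgt}.
\end{proof}

We now extend \eqref{eq:trace} to measures. Set
\[
P(r)=2(g-1)r\tanh(\pi r),\qquad W(t)=\frac{t}{\sinh(t/2)},
\]
and, for $t>0$,
\[
\TT f(t)=\sum_{k\ge1}\frac{tf(kt)}{\sinh(kt/2)},\qquad K(t,r)=\frac1\pi\sum_{k\ge1}\frac{t\cos(krt)}{\sinh(kt/2)} .
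\]
Let $\TT_{2}f$ and $K_{2}$ denote the same sums restricted to $k\ge2$. Then $\TT f=Wf+\TT_{2}f$, and Fourier inversion gives
\begin{equation}\label{eq:inversion}
\TT f(t)=\int_{0}^{\infty}\hat f(r)K(t,r)\dd r,\qquad \TT_{2}f(t)=\int_{0}^{\infty}\hat f(r)K_{2}(t,r)\dd r .
\end{equation}
Differentiating termwise we find, with absolute constants and for $0\le i,j\le3$,
\begin{equation}\label{eq:Klarge}
\partial_{t}^{i}\partial_{r}^{j}K(t,r)\ll(1+|r|)^{i}t^{j+1}e^{-t/2},\qquad \partial_{r}^{j}K_{2}(t,r)\ll t^{j+1}e^{-t}\qquad(t\ge1),
\end{equation}
as well as
\begin{equation}\label{eq:Ksmall}
|K(t,r)|\le K(t,0)\asymp\log(2/t),\qquad \partial_{r}K(t,r),\ \partial_{r}^{2}K(t,r)\ll1\qquad(0<t\le1).
\end{equation}

By a \emph{solution} we mean a pair $(\mu,\nu)$ of non-negative measures on $(0,\infty)$ such that $\int(1+r)^{-4}\dd\mu(r)<\infty$ and
\begin{equation}\label{eq:extended}
\hat f(i/2)+\int\hat f\dd\mu=\int_{0}^{\infty}\hat f(r)P(r)\dd r+\int\TT f\dd\nu\qquad(f\in\FF),
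\end{equation}
with absolutely convergent integrals. If $\mu=\sum_{j\ge1}\delta_{r_{j}}$ and $\nu=\sum_{j\ge1}\delta_{\ell_{j}}$ for sequences tending to infinity, a solution is a Selberg system with $\lambda_{1}>1/4$.

There is a simple absolutely continuous solution. Define
\[
\rho_{*}(t)=\sum_{n\ge1,\ n\text{ odd}}\frac{t^{n-1}}{n!\,\zeta(n+1)} .
\]
The factors $\zeta(n+1)$ compensate for the iterates $k\ge2$. They come from Gram's series, which takes care of prime powers in the same way in \cite{BDR,BV}.

\begin{lemma}\label{lem:basic}
The pair $(P(r)\dd r,\rho_{*}(t)\dd t)$ is a solution. Moreover,
\begin{equation}\label{eq:rhostar}
W(t)\rho_{*}(t)=e^{t/2}+O(1)\quad(t>0),\qquad \frac{e^{t}}{4t}\le\rho_{*}(t)\le\frac{e^{t}}{2t}\quad(t\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Put $a(t)=t\rho_{*}(t)$. Then $\sum_{k\ge1}a(s/k)/k=\sinh s$, and the substitution $s=kt$ gives
\[
\int_{0}^{\infty}\TT f(t)\rho_{*}(t)\dd t=\int_{0}^{\infty}f(s)\frac{\sinh s}{\sinh(s/2)}\dd s=\hat f(i/2).
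\]
From $6/\pi^{2}\le1/\zeta(n+1)\le1$ and $1-1/\zeta(n+1)\le2^{1-n}$ we get $(6/\pi^{2})\sinh t\le a(t)\le\sinh t$ and $\sinh t-a(t)\le2\sinh(t/2)$. These inequalities imply \eqref{eq:rhostar}.
\end{proof}

\section{Discretizing both sides}\label{sec:discrete}

Let $L\ge1$ and $1\le\theta\le2$. A \emph{template of level $L$ and margin $\theta$} is a solution of the form
\[
\mu=\mu^{\at}+D(r)\dd r,\qquad \nu=\nu^{\at}+1_{[L,\infty)}(t)\rho(t)\dd t,
\]
subject to the following conditions. The measures $\mu^{\at}$ and $\nu^{\at}$ are sums of unit masses, with repetitions allowed and finitely many in each bounded set. The function $D\in C^{2}(\R)$ is even, $\rho$ is measurable, and
\begin{gather}
D(r)\ge\theta\max\bigl(L^{8},|r|^{4/5}\bigr),\qquad |D'(r)|,\ |D''(r)|\le\theta^{-1}D(r)^{5/4}\qquad(r\in\R),\label{eq:T1}\\
\frac{\theta e^{t}}{8t}\le\rho(t)\le\frac{e^{t}}{\theta t}\qquad(t\ge L).\label{eq:T2}
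\end{gather}

\begin{theorem}\label{th:discrete}
There is an absolute constant $L_{0}$ with the following property. For every template of level $L\ge L_{0}$ and margin $1$ there exists a Selberg system of the same genus with $\lambda_{1}>1/4$ such that
\[
\sum_{j\ge1}\delta_{r_{j}}\ge\mu^{\at},\qquad\sum_{j\ge1}\delta_{\ell_{j}}\ge\nu^{\at},
\]
the second inequality being an equality on $(0,L]$. Furthermore,
\begin{equation}\label{eq:count}
\#\{j:\ell_{j}\le t\}=\nu((0,t])+O(t^{2}e^{t/2})\qquad(t\ge1).
\end{equation}
\end{theorem}

\begin{proof}
All implied constants in this proof are absolute. Let $V$ be the set of real even functions $v\in C^{2}(\R)$ with $|v|,|v'|,|v''|\le D/2$. It is non-empty, closed and convex. To each $v\in V$ we associate eigenvalues, then lengths, and finally a new function $v^{*}\in V$. We use the sawtooth function $\sigma(y)=\lfloor y+1/2\rfloor-y$ and its second primitive $\sigma_{2}$, the $1$-periodic $C^{1}$ function equal to $y/24-y^{3}/6$ on $[-1/2,1/2]$.

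\medskip
\emph{The eigenvalues.} Put $\Phi(r)=\int_{0}^{r}(D+v)$. This is an odd $C^{3}$ function with $D/2\le\Phi'\le3D/2$ and $\Phi'',\Phi'''\ll D^{5/4}$. Let $\mu_{v}$ be the sum of the unit masses at the points $r>0$ where $\Phi(r)\in\Z+1/2$, so that
\[
\mu_{v}=(D+v)\dd r+\mathrm{d}\sigma(\Phi).
\]
Write $\AAA h=(h/\Phi')'$. For $f\in\FF$ we integrate by parts three times. As $\hat f$ is an even Schwartz function and $\sigma(\Phi(0))=0$, there are no boundary terms, and
\[
\int_{0}^{\infty}\hat f\dd\sigma(\Phi)=-\frac12\int_{\R}\hat f'\,\sigma(\Phi)\dd r=-\frac12\int_{\R}(\AAA^{2}\hat f')\,\sigma_{2}(\Phi)\dd r .
\]
By \eqref{eq:T1},
\begin{align}
\AAA^{2}h&=\frac{h''}{(\Phi')^{2}}-\frac{3\Phi''h'}{(\Phi')^{3}}+\Bigl(\frac{3(\Phi'')^{2}}{(\Phi')^{4}}-\frac{\Phi'''}{(\Phi')^{3}}\Bigr)h\notag\\
&\ll\frac{|h|+|h'|+|h''|}{D^{3/2}}\ll\frac{|h|+|h'|+|h''|}{(1+|r|)^{6/5}}.\label{eq:A2}
\end{align}
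Now $\hat f'(r)=-2\int_{0}^{\infty}f(t)h_{t}(r)\dd t$ with $h_{t}(r)=t\sin(rt)$. Fubini's theorem therefore gives
\begin{equation}\label{eq:spectralerror}
\int\hat f\dd\mu_{v}=\int_{0}^{\infty}\hat f\,(D+v)\dd r+\int_{0}^{\infty}f(t)u(t)\dd t,
\end{equation}
where $u$ is the continuous function
\begin{equation}\label{eq:u}
u(t)=\int_{\R}(\AAA^{2}h_{t})\,\sigma_{2}(\Phi)\dd r\ll(1+t)^{3}.
\end{equation}

\medskip
\emph{The lengths.} For $t\ge L$ put
\[
\Psi(t)=\int_{L}^{t}\Bigl(\rho+\frac{u}{W}\Bigr).
\]
By \eqref{eq:u} we have $u/W\ll t^{2}e^{t/2}$. If $L_{0}$ is large, then $|u/W|\le\rho/2$ by \eqref{eq:T2}, so $\Psi$ is continuous, strictly increasing and unbounded. Let $\nu_{v}$ be the sum of the unit masses at the points $t>L$ where $\Psi(t)\in\Z+1/2$. On $(L,\infty)$ we have
\begin{equation}\label{eq:nuv}
\nu_{v}=\Bigl(\rho+\frac uW\Bigr)\dd t+\mathrm{d}\sigma(\Psi).
\end{equation}

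\medskip
\emph{The fixed point.} Define
\begin{align}
v^{*}(r)={}&-\int_{L}^{\infty}\partial_{t}K(t,r)\,\sigma(\Psi(t))\dd t+\int_{L}^{\infty}K_{2}(t,r)\frac{u(t)}{W(t)}\dd t\notag\\
&-\frac1\pi\int_{0}^{L}u(t)\cos(rt)\dd t.\label{eq:vstar}
\end{align}
This function is even, and by \eqref{eq:Klarge} it may be differentiated three times under the integral signs. Let $0\le j\le3$. Since $\sigma(\Psi(L))=0$, the $j$th derivative of the first term is the sum of the Stieltjes integrals
\[
\int_{(s,s+1]}\partial_{r}^{j}K(t,r)\dd\sigma(\Psi(t)),\qquad s=L,L+1,\dots.
\]
The variation of $\sigma(\Psi)$ on $[s,s+1]$ is $O(e^{s})$. Estimating either directly or after integration by parts, we bound each of these integrals by a constant times
\[
s^{4}e^{-s/2}\min(e^{s},1+|r|)\le s^{4}e^{-s/6}(1+|r|)^{2/3}.
\]
The $j$th derivatives of the other two terms in \eqref{eq:vstar} are $O(1)$ and $O(L^{7})$. Hence
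\begin{equation}\label{eq:vbound}
(v^{*})^{(j)}(r)\ll e^{-L/7}(1+|r|)^{2/3}+L^{7}\ll D(r)/L\qquad(0\le j\le3).
\end{equation}
For large $L_{0}$ it follows that $v\mapsto v^{*}$ maps $V$ into itself. Its image is relatively compact in $C^{2}(\R)$, by \eqref{eq:vbound} and the Arzel\`a--Ascoli theorem.

The map is also continuous. Let $v_{n}\to v$ in $V$, and attach the index $n$ to the associated objects. Then $\Phi_{n}$ converges to $\Phi$ pointwise together with its first three derivatives. By \eqref{eq:A2} and dominated convergence, $u_{n}\to u$ pointwise, and then $\Psi_{n}\to\Psi$ pointwise by \eqref{eq:u}. Since $\Psi$ is strictly increasing, $\sigma(\Psi_{n})\to\sigma(\Psi)$ outside a countable set. Dominated convergence in \eqref{eq:vstar} gives $v_{n}^{*}\to v^{*}$ pointwise, and relative compactness upgrades this to convergence in $C^{2}(\R)$.

By the Schauder--Tychonoff theorem, a continuous map of a non-empty closed convex subset of a Fr\'echet space into itself has a fixed point if its image is relatively compact. We may thus fix $v\in V$ with $v^{*}=v$.

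\medskip
\emph{The trace formula.} Put $\tilde\mu=\mu^{\at}+\mu_{v}$ and $\tilde\nu=\nu^{\at}+\nu_{v}$. From \eqref{eq:vstar} and \eqref{eq:inversion},
\[
\int_{0}^{\infty}\hat fv\dd r=\int_{L}^{\infty}\TT f\dd\sigma(\Psi)+\int_{L}^{\infty}\TT_{2}f\,\frac uW\dd t-\int_{0}^{L}fu\dd t .
\]
We insert this in \eqref{eq:spectralerror}. Using $\TT f=Wf+\TT_{2}f$ and \eqref{eq:nuv}, we obtain
\[
\int\hat f\dd(\tilde\mu-\mu)=\int_{L}^{\infty}\TT f\dd\sigma(\Psi)+\int_{L}^{\infty}\TT f\,\frac uW\dd t=\int\TT f\dd(\tilde\nu-\nu).
\]
Also $\int(1+r)^{-4}\dd\tilde\mu<\infty$, because $\Phi'\le3D/2$. So $(\tilde\mu,\tilde\nu)$ is a solution, and its atoms form the required Selberg system. The estimate \eqref{eq:count} follows from \eqref{eq:nuv}.
\end{proof}

\section{Large multiplicities}\label{sec:clusters}

Since Theorem \ref{th:discrete} preserves atoms, we can produce oscillation by placing heavy atoms in the template. We add them one group at a time. Call a template \emph{tame} if $D-P$, $D'$ and $D''$ are bounded and $\rho(t)\sim e^{t}/(2t)$ as $t\to\infty$.

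In the next three lemmas $(\mu,\nu)$ is a fixed tame template of level $L$ and margin $\theta$, and $1<\theta'<\theta$. A \emph{remote modification} of $(\mu,\nu)$ is a family $(\mu_{s},\nu_{s})$, defined for all large real $s$, of tame templates of level $L$ and margin $\theta'$ which retain the atoms of $(\mu,\nu)$ and satisfy the following as $s\to\infty$:
\begin{itemize}
\item $D_{s}\to D$ in $C^{2}(\R)$, and $\int(1+r)^{-4}\dd|\mu_{s}-\mu|\to0$;
\item on any given bounded interval, eventually $\nu_{s}=\nu$ and $\mu_{s}^{\at}=\mu^{\at}$.
\end{itemize}

\begin{lemma}\label{lem:perturb}
Let $E_{s}$ be even functions tending to $0$ in $C^{2}(\R)$. Suppose that, with $C,\varepsilon>0$ independent of $s$,
\[
E_{s}(r)\ge-2(1-\varepsilon)(g-1)|r|-C,\qquad|E_{s}^{(j)}(r)|\le C(1+|r|)^{9/8}\quad(j=0,1,2).
\]
Then $D+E_{s}$ satisfies \eqref{eq:T1} with margin $\theta'$ for large $s$, and $\int_{0}^{\infty}|E_{s}(r)|(1+r)^{-4}\dd r\to0$.
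\end{lemma}

\begin{proof}
By tameness, $D+E_{s}\ge\varepsilon|r|$ for large $|r|$, and the first two derivatives of $D+E_{s}$ are $O(|r|^{9/8})$ there, uniformly in $s$. So \eqref{eq:T1} holds with margin $2$ outside a compact set independent of $s$. On that set it holds with margin $\theta'$ for large $s$, because $E_{s}\to0$. The last assertion follows by dominated convergence.
\end{proof}

A multiple length is created by concentrating part of the density $\rho$ from a short interval at its midpoint.

\begin{lemma}\label{lem:length}
There is an absolute constant $c>0$ such that, for any integers $0\le M_{b}\le ce^{3b/4}/b$, there is a remote modification $(\mu_{b},\nu_{b})$ with $\nu_{b}^{\at}\ge M_{b}\delta_{b}$. It is given by
\begin{equation}\label{eq:box}
\nu_{b}=\nu+M_{b}\delta_{b}-\frac{M_{b}H}{2}1_{[b-1/H,\,b+1/H]}(t)\dd t,\qquad H=e^{b/4},
\end{equation}
and $\mu_{b}=\mu+E_{b}(r)\dd r$, where $E_{b}(r)=\int K(t,r)\dd(\nu_{b}-\nu)(t)$.
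\end{lemma}

\begin{proof}
By \eqref{eq:inversion}, the identity \eqref{eq:extended} is preserved. The density removed in \eqref{eq:box} is at most $ce^{b}/(2b)$. If $c\le1/4$, tameness shows that the remaining density on $[b-1/H,b+1/H]$ is at least $e^{t}/(4t)$ for large $b$. Hence \eqref{eq:T2} persists.

We estimate $E_{b}$ by \eqref{eq:Klarge}, either trivially or by Taylor's formula at $t=b$, in which the constant and linear terms cancel. For $j=0,1,2$ this gives, with an absolute constant,
\[
E_{b}^{(j)}(r)\ll M_{b}b^{j+1}e^{-b/2}\min\Bigl(1,\frac{(1+|r|)^{2}}{H^{2}}\Bigr)\le cb^{j}\min\Bigl(H,\frac{(1+|r|)^{2}}{H}\Bigr).
\]
The last minimum is at most $1+|r|$, so $|E_{b}(r)|\le1+|r|$ if $c$ is small enough. It is also at most $H^{-1/8}(1+|r|)^{9/8}$, and $b^{2}H^{-1/8}\to0$. Thus Lemma \ref{lem:perturb} applies with $\varepsilon=1/2$. For fixed $b$ the functions $E_{b}^{(j)}$ are bounded, so the new template is tame.
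\end{proof}

For eigenvalues we want the optimal constant. To get it we replace almost all of the density $D$ near a given height by atoms in arithmetic progression.

\begin{lemma}\label{lem:eigen}
Let $0<\varepsilon<1/10$. There is a remote modification $(\mu_{R},\nu_{R})$ such that $\mu_{R}$ has an atom at $R$ of mass at least $(1-5\varepsilon)2\pi(g-1)R/\log R$.
\end{lemma}

\begin{proof}
Choose $\chi\in\FF$ supported in $(-1,1)$ and equal to $1$ on $[-1+\varepsilon,1-\varepsilon]$. Poisson summation gives $\sum_{k\in\Z}\hat\chi(y-2\pi k)=1$. Let $w(y)=\max(0,1-|y|/J)$. This function has Lipschitz constant $1/J$ and $\hat\chi$ decays rapidly, so we can fix $J$ so large that
\begin{equation}\label{eq:comb}
\sum_{k}w(k)\hat\chi(y-2\pi k)=w\Bigl(\frac{y}{2\pi}\Bigr)+O\Bigl(\frac1J\Bigr)\le1+\varepsilon\qquad(y\in\R).
\end{equation}
For large $R$ and $|k|\le J$ set
\[
S=2(1+2\varepsilon)\log R,\qquad R_{k}=R+\frac{2\pi k}{S},\qquad n_{k}=\Bigl\lfloor(1-2\varepsilon)\frac{4\pi(g-1)R}{S}\,w(k)\Bigr\rfloor .
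\]
Then $n_{0}$ is at least the required mass. Define
\begin{align*}
B(r)&=\frac{S}{2\pi}\sum_{k}n_{k}\bigl(\hat\chi(S(r-R_{k}))+\hat\chi(S(r+R_{k}))\bigr),\\
U(t)&=2\bigl(1-\chi(t/S)\bigr)\sum_{k}n_{k}\cos(R_{k}t).
\end{align*}
By Fourier inversion,
\begin{equation}\label{eq:BU}
\sum_{k}n_{k}\hat f(R_{k})-\int_{0}^{\infty}\hat fB\dd r=\int_{0}^{\infty}fU\dd t\qquad(f\in\FF).
\end{equation}
Note that $U\ll R$, and that $U$ vanishes for $0\le t\le t_{R}\coloneqq(2+\varepsilon)\log R$, because $t_{R}\le(1-\varepsilon)S$. We now put
\[
\nu_{R}=\nu+\frac{U}{W}\dd t,\qquad\mu_{R}=\mu+\sum_{k}n_{k}\delta_{R_{k}}+E_{R}(r)\dd r,
\]
where
\begin{equation}\label{eq:ER}
E_{R}(r)=-B(r)+\int_{t_{R}}^{\infty}K_{2}(t,r)\frac{U(t)}{W(t)}\dd t .
\end{equation}
By \eqref{eq:BU} and \eqref{eq:inversion}, both sides of \eqref{eq:extended} change by $\int\TT f\cdot U/W\dd t$.

It remains to check the inequalities. For $t\ge t_{R}$ we have $U/W\ll Re^{t/2}/t\le R^{-\varepsilon/2}e^{t}/t$. So \eqref{eq:T2} holds with margin $\theta'$ for large $R$, and the asymptotic behavior of $\rho$ is unchanged. By \eqref{eq:Klarge}, the integral in \eqref{eq:ER} and its first two derivatives are $O(R^{-\varepsilon/2}\log^{2}R)$, uniformly in $r$.

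As $B$ is even, we may take $r\ge0$. If $|r-R|\ge\sqrt R$, the decay of $\hat\chi$ gives $B,B',B''\ll1/R$. If $|r-R|<\sqrt R$, then $B,B',B''\ll RS^{2}$, and by \eqref{eq:comb}
\[
B(r)\le2(1-2\varepsilon)(1+\varepsilon)(g-1)R+O(S)\le2(1-\varepsilon)(g-1)r
\]
for large $R$. Thus Lemma \ref{lem:perturb} applies to $E_{R}$, and the new template is tame. Finally, the new atoms contribute $O(R^{-3})$ to $\int(1+r)^{-4}\dd\mu_{R}$.
\end{proof}

We now apply the two constructions infinitely often.

\begin{proposition}\label{prop:limit}
Let $(\mu_{0},\nu_{0})$ be a tame template of level $L\ge L_{0}$ and margin $2$. Then there is a Selberg system with all the properties in Theorem \ref{th:main}, whose lengths in $(0,L]$ are the atoms of $\nu_{0}$ in that interval, with the same multiplicities.
\end{proposition}

\begin{proof}
We define tame templates $(\mu_{n},\nu_{n})$ of level $L$ and margin $1+2^{-n}$ recursively. For odd $n$ we apply Lemma \ref{lem:length} to $(\mu_{n-1},\nu_{n-1})$ with $b=b_{n}$ and $M_{b}=\lfloor ce^{3b/4}/b\rfloor$. For even $n$ we apply Lemma \ref{lem:eigen} with $\varepsilon=1/(10n)$ and $R=T_{n}$. We take $b_{n}$ and $T_{n}$ so large that
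\[
\max_{j\le2}\,\sup_{|r|\le n}\bigl|D_{n}^{(j)}(r)-D_{n-1}^{(j)}(r)\bigr|\le2^{-n},\qquad\int(1+r)^{-4}\dd|\mu_{n}-\mu_{n-1}|\le2^{-n},
\]
and that $\nu_{n}=\nu_{n-1}$ and $\mu_{n}^{\at}=\mu_{n-1}^{\at}$ on $(0,L+n]$. Since every sufficiently large real number is admissible as $b_{n}$, we can also make the numbers $e^{b_{n}}$ algebraically independent.

The measures then converge to a pair $(\mu,\nu)$ which satisfies \eqref{eq:T1} and \eqref{eq:T2} with margin $1$. We may pass to the limit in \eqref{eq:extended}, since $\hat f(r)\ll(1+r)^{-4}$ and $\TT f$ vanishes for large $t$. So $(\mu,\nu)$ is a template, and we apply Theorem \ref{th:discrete} to it.

In the resulting system, $\psi$ has a jump of at least $2b_{n}M_{b_{n}}\sim2cx^{3/4}$ at $x=e^{b_{n}}$. This proves (1). Next, $m(T_{n})\ge(1-o(1))2\pi(g-1)T_{n}/\log T_{n}$. Together with Proposition \ref{prop:upper} this proves (2), as $m(T_{n})$ is a jump of $N$. Assertion (3) holds by the choice of the $b_{n}$.
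\end{proof}

\section{Systems of arbitrary genus}\label{sec:anygenus}

It remains to find a tame template to start from. We delete the part of $\rho_{*}$ below $L$ and put in a single length $\ell\le L$ of multiplicity $M$. That is, we take
\begin{equation}\label{eq:seed}
\nu_{0}=M\delta_{\ell}+1_{[L,\infty)}(t)\rho_{*}(t)\dd t,\qquad\mu_{0}=D(r)\dd r,
\end{equation}
where
\begin{equation}\label{eq:seedD}
D(r)=P(r)+MK(\ell,r)-\int_{0}^{L}K(t,r)\rho_{*}(t)\dd t .
\end{equation}
By Lemma \ref{lem:basic} and \eqref{eq:inversion}, this pair satisfies \eqref{eq:extended}, as well as \eqref{eq:T2} with margin $2$. The conditions for tameness follow from \eqref{eq:Klarge}, \eqref{eq:Ksmall} and \eqref{eq:rhostar}. So only \eqref{eq:T1} has to be arranged. In fixed genus we do this by taking $\ell$ very small.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $L=L_{0}$, $M=1$ and $0<\ell\le1$. The numbers $c_{k}=\ell/\sinh(k\ell/2)$, $k\ge1$, together with $c_{0}=2c_{1}-c_{2}$, form a convex sequence decreasing to $0$. Summing by parts twice expresses $c_{0}/2+\sum_{k\ge1}c_{k}\cos(ky)$ as a combination of Fej\'er kernels with non-negative coefficients. Therefore
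\[
\pi K(\ell,r)\ge-c_{0}/2\ge-c_{1}\ge-2 .
\]
In view of \eqref{eq:Klarge} and \eqref{eq:Ksmall}, there is thus a constant $C$, independent of $\ell$, such that $D\ge P-C$ and $|D'|,|D''|\le C$ on $\R$. So \eqref{eq:T1} holds with margin $2$ outside a compact set that does not depend on $\ell$. On that set $K(\ell,r)\to\infty$ uniformly as $\ell\to0$, by \eqref{eq:Ksmall}. Hence \eqref{eq:T1} holds there as well if $\ell$ is small enough. Proposition \ref{prop:limit} completes the proof.
\end{proof}

Smaller multiplicities give the intermediate exponents.

\begin{corollary}\label{cor:alpha}
Let $g\ge2$ and $1/2\le\alpha\le3/4$. There is a Selberg system of genus $g$ with $\lambda_{1}>1/4$ such that
\[
\psi(x)=x+O\bigl(x^{\alpha}+x^{1/2}\log^{3}x\bigr)\qquad\text{and}\qquad\psi(x)=x+\Omega(x^{\alpha}).
\]
\end{corollary}

\begin{proof}
Starting from the template just constructed, we repeat the proof of Proposition \ref{prop:limit}, but use only Lemma \ref{lem:length}, with $M_{b}=\lfloor ce^{\alpha b}/b\rfloor$. We keep the intervals in \eqref{eq:box} disjoint. The jumps at $x=e^{b_{n}}$ give the $\Omega$-estimate.

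For the upper bound, let $\Delta(t)=\#\{j:\ell_{j}\le t\}-\int_{0}^{t}\rho_{*}$. Each modification \eqref{eq:box} changes $\nu((0,t])$ by at most $M_{b}$, and only for $|t-b|\le1/H$. By \eqref{eq:count}, therefore, $\Delta(t)\ll e^{\alpha t}/t+t^{2}e^{t/2}$ for $t\ge1$. With $y=\log x$, the computation in Lemma \ref{lem:basic} gives
\[
\psi(x)=2(\cosh y-1)+2\sum_{k\ge1}\int_{(0,y/k]}t\dd\Delta(t).
\]
By partial integration, the term $k=1$ is $O(e^{\alpha y}+y^{3}e^{y/2})$, and the terms with $2\le k\le y$ contribute $O(y^{4}e^{3y/8})$. Each term with $k>y$ is $O((y/k)^{2})$, since $\ell_{1}>0$ and $\rho_{*}$ is bounded near $0$. These last terms add up to $O(y)$.
\end{proof}

\section{Systems with large systole}\label{sec:largegenus}

For large $g$ we take $L$ close to $2\log g$ in \eqref{eq:seed}. The integral in \eqref{eq:seedD} is then of size $g$ near $r=0$, where $P(r)\asymp gr^{2}$. It must therefore be cancelled to second order. This dictates the position of the atom: we place it at $L-2$, the center of mass of $e^{t/2}\dd t$ on $(-\infty,L]$.

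\begin{proof}[Proof of Theorem \ref{th:systole}]
All implied constants in this proof are absolute. We use \eqref{eq:seed} with
\[
X=\frac g8,\qquad L=2\log X,\qquad\ell=L-2,\qquad M=\Bigl\lfloor\frac{2X+X/L^{2}}{W(\ell)}\Bigr\rfloor .
\]
Then $\ell>2\log g-7$, and $M\sim X^{2}/(eL)\sim g^{2}/(128e\log g)$ as $g\to\infty$. Since $128e<400$, it suffices by Proposition \ref{prop:limit} to verify \eqref{eq:T1} with margin $2$ for large $g$.

By \eqref{eq:Klarge}, \eqref{eq:Ksmall} and \eqref{eq:rhostar}, the iterates $k\ge2$ contribute $O(L)$ to \eqref{eq:seedD}. Using \eqref{eq:rhostar} once more, we get
\begin{align*}
\pi\bigl(D(r)-P(r)\bigr)&=\Bigl(2X+\frac{X}{L^{2}}\Bigr)\cos(r\ell)-\int_{0}^{L}e^{t/2}\cos(rt)\dd t+O(L)\\
&=\frac{X}{L^{2}}\cos(r\ell)+2X\Re\Bigl\{e^{ir\ell}\Bigl(1-\frac{e^{2ir}}{1+2ir}\Bigr)\Bigr\}+O(L).
\end{align*}
We have
\[
\Bigl|1-\frac{e^{2ir}}{1+2ir}\Bigr|\le2\min(1,r^{2}),\qquad\frac{1-\cos(r\ell)}{L^{2}}\le\min(1,r^{2}),
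\]
and consequently
\[
\pi\bigl(D(r)-P(r)\bigr)\ge\frac{X}{L^{2}}-5X\min(1,r^{2})+O(L).
\]
On the other hand $P(r)\ge\frac g2\min(r^{2},|r|)$, and $5X<\pi g/4$. For large $g$ it follows that
\[
D(r)\ge\frac{P(r)}{2}+\frac{X}{2\pi L^{2}}\ge2\max\bigl(L^{8},|r|^{4/5}\bigr).
\]
Finally, \eqref{eq:Klarge} and \eqref{eq:Ksmall} give $D',D''\ll gL^{2}$, whereas $D^{5/4}\gg g^{5/4}L^{-5/2}$. This proves \eqref{eq:T1} and the theorem.
\end{proof}

\begin{remark}
In the proof of Proposition \ref{prop:limit}, the length $b_{1}$ can be any sufficiently large number with $e^{b_{1}}$ transcendental, while each system has only countably many lengths. Theorems \ref{th:main} and \ref{th:systole} therefore hold for a continuum of distinct systems in each genus to which they apply.
\end{remark}

\end{document}
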